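\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\theoremstyle{definition} \newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcG}{\mathcal{G}}

\title{On Counting Generalized Matchings in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generalized matching problem of Edmonds and Johnson (1970) asks for an
integer solution of $Ax=b$, $0\le x\le c$, where each column of $A$ has
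$\ell_1$-norm at most two. Its two best-known special cases are perfect matchings
in general graphs and contingency tables. Each received a fully polynomial
randomized approximation scheme (FPRAS) in 2026, by methods specific to $0/1$
variables and to bipartite graphs, respectively. We give an approximation scheme
for the whole class. It runs in time $N^{O(\log N)}\poly(1/\eps)$, where $N$ is
the size of the instance in unary. When near-solutions outnumber solutions by at
most a polynomial factor we obtain an FPRAS, which extends the theorem of Jerrum
and Sinclair (1989) to arbitrary multiplicities. In particular, for unary data
there is an FPRAS for the integer $b$-matchings of any graph, and for symmetric
contingency tables, that is, multigraphs with a given degree sequence. The main
tool is a discrete localization lemma that takes the place of canonical paths.
\end{abstract}

\section{Introduction}\label{sec:intro}

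Matching theory extends well beyond matchings. Let $A$ be an $n\times m$ integer
matrix in which the absolute values in each column sum to at most two, and let
\[
  \Omega=\{x\in\Z^m : Ax=b,\ 0\le x\le c\}.
\]
We call $(A,b,c)$ a \textbf{matching system} of size $N=n+m+\sum_e c_e$.
Perfect matchings, capacitated $b$-matchings, integer flows, contingency tables,
and multigraphs with prescribed degrees are all described by matching systems.
Edmonds and Johnson~\cite{EJ} showed that one can decide in polynomial time
whether $\Omega$ is empty. Can we also estimate $Z=|\Omega|$?

Exact counting is \#P-complete already for perfect matchings~\cite{Valiant}.
Jerrum and Sinclair~\cite{JS} analyzed a Markov chain of Broder~\cite{Broder}
and obtained an FPRAS for perfect matchings whenever the near-perfect matchings
are only polynomially more numerous. Jerrum, Sinclair, and Vigoda~\cite{JSV}
removed this hypothesis for bipartite graphs. \v{S}tefankovi\v{c}, Vigoda, and
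Wilmes~\cite{SVW} showed that no chain of the type used in~\cite{JSV} works for
general graphs, and proposed a recursion on factor-critical subgraphs, which may
take exponential time. An FPRAS for perfect matchings in all graphs was recently
given by OpenAI~\cite{OAImatch}; see also Liu and Meng~\cite{LM}.

Variables with more than two values have a separate history. The usual gadgets
that turn a matching system into a graph represent different solutions by
different numbers of perfect matchings, so they do not compute $Z$. For
contingency tables and flows, earlier algorithms needed large margins, few rows,
or smooth margins~\cite{DKM,CDR,BLSY}. These restrictions were also removed by
OpenAI~\cite{OAItables}.

The two recent proofs use different structure. The first exchanges the
alternating cycles of two perfect matchings, and the difference of two integer
solutions has no canonical decomposition into cycles. The second uses quadratic
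forms with one positive eigenvalue, which are built from the division into rows
and columns. To our knowledge, no subexponential approximation scheme was known
for systems that have both odd cycles and multiplicities. Symmetric contingency
tables are the most familiar such systems; see~\cite{MM} for their asymptotic
enumeration when all row sums are equal.

We prove two algorithmic results. For \emph{every} matching system, $Z$ can be
approximated within a factor $1+\eps$ in time $N^{O(\log N)}\poly(1/\eps)$
(Theorem~\ref{thm:main}). Under the hypothesis of Jerrum and Sinclair, the time
is polynomial (Theorem~\ref{thm:js}). This hypothesis always holds for
$b$-matchings with degree upper bounds, and for multigraphs with a given degree
sequence (Corollary~\ref{cor:apps}). We do not obtain polynomial time for all
systems, and unlike~\cite{OAItables} we measure the capacities in unary.

Section~\ref{sec:walk} couples the solutions for two right-hand sides along a
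random alternating walk. For $0/1$ variables, a coupling of this kind was given by
Chen and Gu~\cite{CG}, with an averaging step as in Feder and Mihail~\cite{FM}.
For larger ranges we find each step by a minimax argument, in the spirit of the
localization lemma of Lov\'asz and Simonovits~\cite{LS}. The coupling satisfies two
bounds that replace the encoding argument of~\cite{JS}. In
Sections~\ref{sec:chain} and~\ref{sec:anneal} they yield a restricted Poincar\'e
inequality and the FPRAS. Restricted inequalities appear in~\cite{CVY,OAItables}.
From~\cite{OAItables} we also take the use of a chain observed only at solutions,
and of two copies of each variable.

Section~\ref{sec:recursive} returns to the divide-and-conquer proposal
of~\cite{SVW}. We allow defects on every edge and tune their weights until all
are equally frequent. As in Chen and Liu~\cite{CL}, this is done by gradient
descent. The edges that the chain cannot handle then form clusters that behave
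like blossoms: each rarely contains more than one defect. Similar threshold
clusters are central to~\cite{OAImatch}. By parity, no cluster can contain much
more than half of the edges, so the recursion has logarithmic depth.

\subsection{Matching Systems}

We call the rows of $A$ \textbf{vertices} and the columns \textbf{edges}. An edge
is a \textbf{loop} if its only nonzero entry is $\pm2$, and \textbf{pendant} if
its only nonzero entry is $\pm1$. Zero columns contribute a known factor to $Z$,
and we assume there are none. By~\cite{EJ} we may assume $Z\geq1$. A \textbf{box}
is a product of integer intervals, and $\|\cdot\|$ denotes the $\ell_1$-norm.

We will use weights of the form $w(x)=\prod_e\lambda_e^{x_e}$ with $\lambda_e>0$,
and write $w(S)=\sum_{x\in S}w(x)$. The \textbf{defect} of $x$ is $Ax-b$. For a
box $Q$ let
\[
  Z_Q(d)=w(\{x\in Q: Ax=b+d\}).
\]
We omit $Q$ when it is the full box $0\le x\le c$.

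Restricting a variable to a subinterval gives another matching system after a
translation, so the problem is self-reducible. We use the theorem of Sinclair and
Jerrum in the following form.

\begin{theorem}[Sinclair--Jerrum~\cite{SJ}]\label{thm:boost}
Suppose an oracle approximates, within a factor of $2$, the number of solutions of
each system obtained from $(A,b,c)$ by restricting variables to subintervals. Then
$Z$ can be approximated within a factor $1+\eps$, with probability at least $3/4$,
using $\poly(N,1/\eps)$ time and oracle calls.
\end{theorem}

As usual, failure probabilities are reduced by taking medians.

\subsection{Markov Chains}

Consider a finite Markov chain $P$ that is lazy ($P(x,x)\ge1/2$) and reversible
with respect to positive weights $\pi$, which need not be normalized. Its
\textbf{Dirichlet form} is
$\mcD(f)=\sum_{\{x,y\}}\pi(x)P(x,y)(f(x)-f(y))^2$.

\begin{lemma}\label{lem:trace}
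Let $\Omega_0$ be a set of states carrying at least a $1/K$ fraction of the total
weight, and let $\mu$ be $\pi$ normalized on $\Omega_0$. Suppose that for all $f$,
\[
  \bigl(\E_\mu|f-\E_\mu f|\bigr)^2\le C\,\mcD(f)/\pi(\Omega_0).
\]
Start the chain from a distribution that is at most $4\mu$. Then the state at the
$t$-th return to $\Omega_0$ is within total variation distance $\sqrt{C/t}$ of
$\mu$, and the expected time of this return is at most $4Kt$.
\end{lemma}
\begin{proof}
We use standard facts about the chain $P_0$ observed only on $\Omega_0$
(see~\cite{AF}). It is lazy and reversible for $\mu$. The quantity
$\langle f,(I-P_0)f\rangle_\mu$ equals $\mcD(\tilde f)/\pi(\Omega_0)$, where
$\tilde f$ is the harmonic extension of $f$. The mean return time from $\mu$ is at
most $K$.

Let $h\le4$ be the initial density, so that the density at the $t$-th return is
$h_t=P_0^th\le4$. This bounds the return times. Since the spectrum of $P_0$ lies in
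$[0,1]$, we have $\langle h_t,(I-P_0)h_t\rangle_\mu\le \E_\mu h^2/(2t)\le 2/t$.
The hypothesis now gives $\E_\mu|h_t-1|\le\sqrt{2C/t}$.
\end{proof}

\section{Coupling Along an Alternating Walk}\label{sec:walk}

In this section and the next, the system has no loops. A \textbf{token} is a
signed unit vector $\pm\one_v\in\Z^n$. Every $d\in\Z^n$ is uniquely a sum of
$\|d\|$ tokens, which we call the tokens of $d$. Our first goal is an exchange
inequality.

\begin{theorem}\label{thm:exchange}
Let $\sigma$ be a token of $d-d'$. Then
\[
  \sqrt{Z(d)Z(d')}\le\sum_\tau\sqrt{Z(d-\sigma-\tau)\,Z(d'+\sigma+\tau)},
\]
where $\tau$ ranges over $0$ and the distinct tokens of $d-d'-\sigma$.
\end{theorem}

We begin with a statement about two sequences. For an interval $I$ we write
$a(I)=\sum_{i\in I}a(i)$.

\begin{lemma}\label{lem:intervals}
Let $a,a'$ be real functions on the integer interval $[l,u]$, each with positive
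sum. Suppose $a'([k+1,u])>0$ for some $l\le k<u$. Then there are intervals
$I,J\subsetneq[l,u]$, with $J=I$ or $J=I+1$, such that $a(I)>0$ and $a'(J)>0$.
\end{lemma}
\begin{proof}
Suppose no pair with $J=I$ exists. For $l\le j<u$, each of $a,a'$ is positive on
at least one of $[l,j]$ and $[j+1,u]$, and they are not both positive on the same
side. Hence $a([l,j])$ and $a'([j+1,u])$ are either both positive or both
nonpositive. Call $j$ \emph{good} in the first case. By hypothesis $k$ is good.
Let $I=[i,j]$ be a maximal interval of good indices. Then
\[
  a(I)=a([l,j])-a([l,i-1])>0,\qquad a'(I+1)=a'([i+1,u])-a'([j+2,u])>0,
\]
since each subtracted term is an empty sum or belongs to an index that is not good.
\end{proof}

Let $B=\prod_e[l_e,u_e]$ be a box, and put $|y|=\sum_e(y_e-l_e)$ for $y\in B$.
Given distributions $\mu,\nu$ on $B$ with marginals $\mu_e,\nu_e$, a
\textbf{move} is a triple $(e,I,J)$ of a coordinate and two intervals
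$I,J\subsetneq[l_e,u_e]$ such that $J\in\{I,I+1\}$, $\mu_e(I)>0$, and $\nu_e(J)>0$.

\begin{lemma}[Localization]\label{lem:local}
Suppose $\nu$ is supported on $\{|y|=\beta\}$, where $\beta>0$. Then there is a
distribution $\alpha$ on moves such that
\begin{align}
  \E_\alpha\,\frac{\one[y_e\in I]}{\mu_e(I)}&\le1\quad\text{for all }y\in B,
     \label{eq:src}\\
  \E_\alpha\,\frac{\one[y_e\in J]}{\nu_e(J)}&\le1\quad\text{for all }y\in B
     \text{ with }|y|\le\beta. \label{eq:tgt}
\end{align}
Equality holds in \eqref{eq:src} on the support of $\mu$, and in \eqref{eq:tgt}
on the support of $\nu$.
\end{lemma}
\begin{proof}
A convex combination of these inequalities is given by nonnegative measures $p$
on $B$ and $q$ on $\{|y|\le\beta\}$ with $\|p\|+\|q\|=1$. By the minimax theorem,
it suffices to find, for all such $p,q$ and all $\eta>0$, a move with
$p_e(I)/\mu_e(I)+q_e(J)/\nu_e(J)\le1+2\eta$.

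The signed measures $a=(\|p\|+\eta)\mu-p$ and $a'=(\|q\|+\eta)\nu-q$ both have
total mass $\eta$. Moreover $\sum_y a'(y)|y|\ge\beta\eta>0$. Since
$|y|=\sum_e\sum_{k=l_e}^{u_e-1}\one[y_e>k]$, there are $e$ and $k$ with
$a'_e([k+1,u_e])>0$. Lemma~\ref{lem:intervals} gives $I,J$ with $a_e(I)>0$ and
$a'_e(J)>0$. These inequalities say that $(e,I,J)$ is a move, that
$p_e(I)/\mu_e(I)<\|p\|+\eta$, and that $q_e(J)/\nu_e(J)<\|q\|+\eta$.

For the last claim, the left sides of \eqref{eq:src} and \eqref{eq:tgt} have mean
exactly $1$ under $\mu$ and $\nu$, respectively.
\end{proof}

It will be important that the inequalities also hold off the supports. We now
apply the lemma repeatedly.

\begin{definition}\label{def:walk}
A \textbf{state} consists of a box $Q$ and a list of tokens, no two of them
opposite. Writing $D$ for the sum of the tokens, we require that
\[
  S=\{x\in Q:Ax=b+D\}\quad\text{and}\quad T=\{x\in Q:Ax=b\}
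\]
are nonempty. The \textbf{alternating walk} maintains a state and a point
$X\in S$, initially drawn with probability proportional to $w$. While tokens
remain, it takes the following step.
\begin{enumerate}
\item Select a token, by a rule that depends only on the states so far. Let $v$ be
its vertex. Negating row $v$ for this step if necessary, assume the token is
$-\one_v$.
\item For $x\in Q$, the vector $y(x)=(A_{ve}x_e)_{e\ni v}$ ranges over a box. Let
$\mu$ and $\nu$ be its distributions when $x$ is drawn proportionally to $w$ from
$S$ and from $T$. The value $|y(x)|$ is a constant $\beta$ on $T$ and is smaller
on $S$, so $\beta>0$. Take $\alpha$ from Lemma~\ref{lem:local}, and choose the
move $(e,I,J)$ with probability $\alpha(e,I,J)\one[y_e(X)\in I]/\mu_e(I)$.
\item Restrict $Q$ by the condition $y_e\in J$. If $J=I+1$, add $z=A_{ve}\one_e$
to $X$ and replace the selected token by $Az-\one_v$. This is a token at the other
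end of $e$, which we say has \textbf{arrived along} $z$. If $e$ is pendant, it is
zero and the token disappears. If the new token is opposite to another one, both
disappear.
\end{enumerate}
\end{definition}

We write $Q_j,D_j,S_j,T_j,X_j$ for the values after $j$ steps, and keep them
constant once the walk ends. Let $\mathcal F_j$ be the history of the moves and
states. It determines $\Delta_j=X_j-X_0$ and
\[
  \rho_j=w(T_j)/w(S_j).
\]

\begin{lemma}\label{lem:walk}
The alternating walk has the following properties.
\begin{enumerate}
\item[(a)] Given $\mathcal F_j$, the point $X_j$ is distributed proportionally to
$w$ on $S_j$.
\item[(b)] For each $x\in\Z^m$, the process
$\one[x+\Delta_j\in Q_j]\,w(\Delta_j)/w(S_j)$ is a supermartingale.
\item[(c)] Suppose that, in the notation of the step taken at time $j$, a point
$x\in Q_j$ has $(Ax)_v\le b_v$. Then
\[
  \E\Bigl[\frac{\one[x\in Q_{j+1}]}{w(T_{j+1})}\Bigm|\mathcal F_j\Bigr]
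  \le\frac1{w(T_j)},
\]
with equality if $x\in T_j$.
\item[(d)] The number of steps is at most the sum of the side lengths of $Q_0$.
The final point is distributed proportionally to $w$ on $T_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $z=0$ when $J=I$. If (a) holds at time $j$, the move has conditional
distribution $\alpha$. Given the move, $X_j$ is distributed proportionally to $w$
on $\{x\in S_j:y_e\in I\}$. The translate of this set by $z$ is $S_{j+1}$, and
$w(x+z)=w(x)w(z)$. This proves (a) by induction. It also gives
\[
  w(S_{j+1})=w(S_j)\,\mu_e(I)\,w(z),\qquad w(T_{j+1})=w(T_j)\,\nu_e(J).
\]
Now $x+z\in Q_{j+1}$ exactly when $x\in Q_j$ and $y_e(x)\in I$. So (b) follows from
\eqref{eq:src}, and (c) follows from \eqref{eq:tgt}.

Each step shortens a side of the box. At the end $S=T$, so by (a) and the equality
in (c), the final point equals $x\in T_0$ with probability $w(x)/w(T_0)$.
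\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
By changing $b$ we may assume $d'=0$, and we may assume $Z(d)Z(0)>0$. Start the
walk from the full box and the tokens of $d$. Move only the token $\sigma$, and
stop at the time $t$ when it disappears. Then $D_t=d-\sigma-\tau$ for one of the
listed $\tau$. Call this event $H_\tau$.

On $H_\tau$, every $x\in T_t$ has the form $x'+\Delta_t$, where $x'\in Q_0$ has
defect $\sigma+\tau$. Summing Lemma~\ref{lem:walk}(b) over such $x'$ with weights
$w(x')$ gives $\E[\rho_t;H_\tau]\le Z(\sigma+\tau)/Z(d)$.

Next let $x\in Q_0$ have defect $d-\sigma-\tau$, which is a sum of tokens that do
not move. Before time $t$, any such token at the selected vertex has the same sign
as the selected token. So Lemma~\ref{lem:walk}(c) applies to $x$ for as long as it
remains in the box. Summing over $x$ gives
$\E[\rho_t^{-1};H_\tau]\le Z(d-\sigma-\tau)/Z(0)$.

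By Cauchy--Schwarz, $\Pr(H_\tau)$ is at most the geometric mean of these two
bounds. The probabilities sum to $1$.
\end{proof}

\section{A Broder Chain for Matching Systems}\label{sec:chain}

Broder's chain walks on the matchings with at most two holes. Our version permits
defects only at selected vertices, and sums out the edges away from them.

\begin{definition}\label{def:chain}
Fix a set $W$ of vertices and $0<\kappa\le1$. Give each token $\sigma$ at a vertex
of $W$ a weight $\theta_\sigma>0$, with $\theta_\sigma\theta_{-\sigma}\ge\kappa$.
Let $\theta(d)$ be the product of the weights of the tokens of $d$. Let
$\widehat\Omega$ consist of the points of the full box whose defect $d$ is
supported on $W$ and has $\|d\|\le2$, and put $\pi(x)=w(x)\theta(d)$.

An edge is \textbf{visible} if it is pendant or has an end in $W$. The states of
the chain $\mfX$ are the restrictions $\bar x$ of points $x\in\widehat\Omega$ to
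the visible edges. The weight $\pi(\bar x)$ is the total weight of the points with
that restriction. With probability $1/2$ the chain stays put. Otherwise it adds to
$\bar x$ a uniformly random integer vector of norm at most $2$, and accepts the
result $\bar x'$ with probability $\min\{1,\pi(\bar x')/\pi(\bar x)\}$.
\end{definition}

The state $\bar x$ determines the defect of $x$. We regard functions of the state
as functions on $\widehat\Omega$.

\begin{theorem}\label{thm:poincare}
Let $f$ be a function on the states of $\mfX$, and let $\bar f$ be its
$w$-weighted mean on $\Omega$. Then
\[
  \Bigl(\sum_{x\in\Omega}w(x)\,|f(x)-\bar f|\Bigr)^2
  \le 2^{12}N^8\kappa^{-2}\,\pi(\widehat\Omega)\,\mcD(f).
\]
\end{theorem}

The proof compares solutions that differ in the range of one edge. Let $Q$ be a
sub-box of the full box in which $x_e$ ranges over $[l,u]$. Put
\[
  S^-=\{x\in Q\cap\Omega:x_e<u\},\qquad T^+=\{x\in Q\cap\Omega:x_e>l\},
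\]
and assume both are nonempty. Draw $X_{-1}$ from $S^-$ proportionally to $w$.
Start the alternating walk from $X_0=X_{-1}+\one_e$ and $Q_0=Q\cap\{x_e>l\}$, so
that $T_0=T^+$. There are at most two tokens, those of $A\one_e$, and we regard
them as having arrived along $\one_e$.

\begin{lemma}\label{lem:congestion}
For all $j\ge0$, $d\in\Z^n$, and $x\in Q$,
\[
  \E[\rho_j;\,D_j=d]\le\frac{Z_Q(-d)}{w(S^-)},\qquad
  \E[\rho_j^{-1};\,X_j=x]\le(4m+1)^2\,\frac{w(x)}{w(T^+)}.
\]
\end{lemma}
\begin{proof}
If $D_j=d$, each point of $T_j$ has the form $x'+\one_e+\Delta_j$, where
$x'\in Q$ has defect $-d$. Sum Lemma~\ref{lem:walk}(b) over the points
$x'+\one_e$, with their weights. Since $w(S_0)=\lambda_e w(S^-)$, this gives the
first bound.

By Lemma~\ref{lem:walk}(a), the second expectation equals
$w(x)\,\E[\one[x\in S_j]/w(T_j)]$. We cannot apply Lemma~\ref{lem:walk}(c) to $x$
directly, because the walk may visit a vertex with both signs. Instead we also
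record how the tokens arrive.

Number the tokens $1$ and $2$. The \emph{position} of a token is either
``absent,'' or its vertex together with the vector along which it last arrived.
There are at most $4m+1$ positions, and a position determines the sign of the
token. Fix positions $P_1,P_2$ whose tokens are not opposite and sum to $Ax-b$. It
suffices to show that
\begin{equation}\label{eq:fixedpos}
  \E\Bigl[\frac{\one[x\in Q_j,\text{ and the positions at time $j$ are }P_1,P_2]}
  {w(T_j)}\Bigr]\le\frac1{w(T_0)}.
\end{equation}

When $P_r$ is not ``absent,'' let $v_r$ and $z_r$ be its vertex and vector, and
call token $r$ \emph{late} at time $i$ if its position is not $P_r$. Let $G_i$ be
the event that
\[
  x-\sum_{r\in H}z_r\in Q_i
\]
for every set $H$ of tokens that are late at time $i$ and have the same $v_r$,
including $H=\emptyset$. The event in \eqref{eq:fixedpos} implies $G_j$. So it is
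enough to show that $\one[G_i]/w(T_i)$ is a supermartingale.

First, $G_{i+1}$ implies $G_i$. Consider a set $H$ as above at time $i$. If its
tokens are all still late at time $i+1$, use $Q_{i+1}\subseteq Q_i$. Otherwise one
token $r\in H$ has just arrived along $z_r$. Then $Q_{i+1}-z_r\subseteq Q_i$, and we
apply $G_{i+1}$ to $H\setminus\{r\}$.

Now let $-\one_v$ be the token selected at time $i$. Let $H$ be the set of $r$ for
which the token of $P_r$ is $+\one_v$, and put $x'=x-\sum_{r\in H}z_r$. Each such
$z_r$ has $(Az_r)_v=1$, so $(Ax')_v\le b_v$. There is no token $+\one_v$ at time
$i$, and there is none at time $i+1$ because the system has no loops. So the tokens
in $H$ are late at both times. Thus $G_i$ implies $x'\in Q_i$, and $G_{i+1}$
implies $x'\in Q_{i+1}$. Lemma~\ref{lem:walk}(c), applied to $x'$, gives the
supermartingale inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
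Call two states adjacent if their difference has norm at most $2$. Let
$\Gamma(\bar x)^2$ be the sum of $(f(\bar x)-f(\bar x'))^2$ over the adjacent
$\bar x'$ with $\pi(\bar x')\ge\pi(\bar x)$. For adjacent states,
\begin{equation}\label{eq:gamma}
  |f(\bar x)-f(\bar x')|\le\Gamma(\bar x)+\Gamma(\bar x').
\end{equation}
For a box $Q$, write $\pi(Q)=\pi(Q\cap\widehat\Omega)$ and
$\mcG(Q)=\sum_{x\in Q\cap\widehat\Omega}\pi(x)\Gamma(x)^2$. Each adjacent state is
proposed with probability at least $1/(8N^2)$, so the full box has
$\mcG\le16N^2\mcD(f)$.

Run the walk from $S^-$ to $T^+$, always selecting a token outside $W$ if there is
one. Call a time \emph{recorded} if $X_j\in\widehat\Omega$. This includes time
$-1$ and the final time. A token outside $W$ that uses a visible edge enters $W$ or
disappears. Moreover, the first change after a recorded time either uses a visible
edge and leaves at most one token outside $W$, or is the initial change of an
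invisible edge. Hence at most two unit changes are made to visible edges between
consecutive recorded times, and the corresponding states are adjacent.

We have $1/\theta(d)\le\theta(-d)/\kappa^2$ for the permitted defects. By
Cauchy--Schwarz and Lemma~\ref{lem:congestion}, for each $j\geq 0$,
\begin{align*}
  \E[\Gamma(X_j);X_j\in\widehat\Omega]^2
  &\le\E\Bigl[\frac{\rho_j}{\theta(D_j)};X_j\in\widehat\Omega\Bigr]\,
     \E\Bigl[\frac{\theta(D_j)\Gamma(X_j)^2}{\rho_j};X_j\in\widehat\Omega\Bigr]\\
  &\le\frac{\pi(Q)}{\kappa^2w(S^-)}\cdot\frac{(4m+1)^2\,\mcG(Q)}{w(T^+)}.
\end{align*}
The final bound also holds for $j=-1$, since $w(T^+)\le\pi(Q)$. There are at most
$N$ times to consider. Let $f^-$ and $f^+$ be the means of $f$ on $S^-$ and $T^+$.
Then \eqref{eq:gamma} and Lemma~\ref{lem:walk}(d) give
\begin{equation}\label{eq:transport}
  \sqrt{w(S^-)w(T^+)}\;|f^--f^+|\le
  \Theta(Q):=8N^2\kappa^{-1}\sqrt{\pi(Q)\mcG(Q)}.
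\end{equation}
The only property of $\Gamma$ used in deriving \eqref{eq:transport} was
\eqref{eq:gamma}. So we may change or rescale the weights $w$ while keeping
$\Gamma$ fixed.

Let $\omega_k$ be the weight of the solutions in $Q$ with $x_e=k$, and let $f_k$ be
the mean of $f$ on them. We claim that for $i<k$ with $\omega_i\omega_k>0$,
\begin{equation}\label{eq:slices}
  \min\{\omega_i,\omega_k\}\,|f_i-f_k|\le\Theta(Q).
\end{equation}
Restrict $x_e$ to $[i,k]$. Multiply $w$ by the geometric sequence in $x_e$ that
gives both end slices the weight $\min\{\omega_i,\omega_k\}$. This factor is at
most $1$, so $\Theta$ does not increase. Now $S^-$ and $T^+$ have equal weight, and
their common slices cancel in $f^--f^+$. Thus \eqref{eq:transport} becomes
\eqref{eq:slices}.

Let $f_Q$ be the mean of $f$ on $Q\cap\Omega$, and let $k^*$ maximize $\omega_k$. By
\eqref{eq:slices},
\[
  \sum_k\omega_k|f_k-f_Q|\le2\sum_k\omega_k|f_k-f_{k^*}|\le2c_e\,\Theta(Q).
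\]
Finally, reveal the edges one at a time, and write $f-\bar f$ as the sum of the
successive changes in its conditional mean. The boxes $Q$ obtained by fixing the
edges before $e$ are disjoint. By Cauchy--Schwarz, their values $\Theta(Q)$ sum to
at most $32N^3\kappa^{-1}(\pi(\widehat\Omega)\mcD(f))^{1/2}$. Since
$\sum_e2c_e\le2N$, the theorem follows.
\end{proof}

\section{Simulated Annealing}\label{sec:anneal}

We return to unweighted systems and allow loops again. A \textbf{near-solution} is
a point of the full box whose defect has norm at most $2$.

\begin{theorem}\label{thm:js}
Given a matching system and a number $\varrho$ such that there are at most
$\varrho Z$ near-solutions, one can approximate $Z$ within a factor $1+\eps$, with
probability at least $3/4$, in time $\poly(N,\varrho,1/\eps)$.
\end{theorem}

This theorem and the recursive algorithm use the same relaxation. From now on $m$
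denotes the number of non-pendant edges. If $m=0$, the vertices are independent
and $Z$ can be computed by dynamic programming, so we assume $m\ge1$.

\begin{definition}\label{def:relax}
Let $R=400N$. The \textbf{relaxed system} replaces each non-pendant variable $x_e$
by two \textbf{halves} $y_e,y'_e\in[0,c_e]$, one for each end of $e$. (Both halves
of a loop lie at the same vertex.) It has a new vertex, the \textbf{midpoint} of
$e$, with the constraint
\[
  y_e-y'_e=p_{e,+}-p_{e,-},\qquad p_{e,+},\,p_{e,-}\in[0,R].
\]
The $2m$ pairs $u=(e,\pm)$ are called \textbf{sites}, and we identify them with the
tokens at the midpoints. The variables $p_u$ are the \textbf{slacks}. Given
activities $s_u>0$, a solution has weight $\prod_us_u^{p_u}$. We write $\mu_s$ for
the resulting distribution, and put $r_e=s_{e,+}s_{e,-}$.
\end{definition}

The relaxed system has no loops and has size $\poly(N)$. Its solutions with $p=0$
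are the solutions of the original system. Let $Z_s(d)$ be its total weight when
$d_e$ is added to the right side of the constraint at the midpoint of $e$.

\begin{lemma}\label{lem:absorb}
If $u$ is a site of $e$ and $\|d\|\le2$, then $s_uZ_s(d+u)\le(1+r_e)Z_s(d)$.
\end{lemma}
\begin{proof}
Take a configuration counted by $Z_s(d+u)$. If $p_u<R$, increase $p_u$ by one. If
$p_u=R$, then $p_{-u}\ge R-c_e-3>0$, and we decrease $p_{-u}$ by one. Each of these
maps is an injection into the configurations counted by $Z_s(d)$. They multiply
the weight by $s_u$ and by $1/s_{-u}$, respectively.
\end{proof}

Given $0<\kappa\le1$, call a non-pendant edge \textbf{light} if $r_e\ge\kappa$, and
\textbf{heavy} otherwise. A \textbf{cluster} is a connected component of the heavy
edges in the original graph. A \textbf{cluster system} is a matching system on the
edges and vertices of one cluster, with an arbitrary right-hand side and with
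variables restricted to subintervals. It has size at most $N$ and no pendant edges.

\begin{lemma}\label{lem:anneal}
Let $s^0=(1,\dots,1),s^1,\dots,s^t$ be activities, all with $r_e\le3$ for every $e$.
Suppose each step changes the weight of every configuration by a factor in
$[1/2,2]$. Suppose also that we have an approximation scheme for the cluster systems
of all the $s^j$. Then we can sample from $\mu_{s^t}$ within total variation distance
$\eta$, and estimate $Z_{s^t}(0)$ within a factor $1+\eta$ with probability $1-\eta$.
The time, the number of calls to the scheme, and the inverse accuracy of each call
are $\poly(N,t,1/\kappa,1/\eta)$.
\end{lemma}
\begin{proof}
At $s^0$, summing over the slacks gives the halves the weight
$\prod_e(R+1-|y_e-y'_e|)$, which lies between $(R+1)^m/2$ and $(R+1)^m$. The
constraints at the original vertices involve disjoint sets of variables, so their
solutions can be counted and sampled by dynamic programming. Rejection sampling
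therefore samples $\mu_{s^0}$ and estimates $Z_{s^0}(0)$.

At a later $s=s^j$, use the chain $\mfX$ on the relaxed system, with $W$ the set of
midpoints of light edges and $\theta_u=s_u$. By Lemma~\ref{lem:absorb},
$\pi(\widehat\Omega)\le16(2m+1)^2Z_s(0)$. So Theorem~\ref{thm:poincare} supplies the
hypotheses of Lemma~\ref{lem:trace} for the states of defect zero, with
$C,K\le\poly(N,1/\kappa)$. Since $\mu_{s^{j-1}}\le4\mu_{s^j}$, a sample from the
previous stage is a valid start.

The invisible edges are the halves of heavy edges. For each heavy edge, the visible
slacks fix $y_e-y'_e$. After eliminating $y'_e$, we see that $\pi(\bar x)$ is an
explicit factor times a product of solution counts of cluster systems. The given
scheme therefore approximates the acceptance probabilities, and zero weights are
recognized exactly by~\cite{EJ}. It also lets us fill in the invisible edges of the
final state one at a time, with approximately correct conditional
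probabilities~\cite{JVV}.

We stop each run after polynomially many steps, using Markov's inequality, and
couple it with the run that uses exact weights. The total variation errors add over
the steps and stages, so polynomial accuracy suffices everywhere, including for the
real numbers $s_u$. Independent samples are produced by repeating the whole
procedure. Finally, $Z_{s^j}(0)/Z_{s^{j-1}}(0)$ is the mean under $\mu_{s^{j-1}}$ of a
variable in $[1/2,2]$. We estimate these ratios and multiply them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:js}]
Let $Y(d)$ count the assignments that satisfy the constraints at the original
vertices and have $y-y'=d$. Thus $Y(0)=Z$. If $\|d\|\le2$, setting $x_e=y'_e$ maps
these assignments injectively to near-solutions, so $Y(d)\le\varrho Z$.

Put $C=(m+1)^2\varrho$. We claim that $Y(d)\le C^{\|d\|}Z$ for all $d$. Apply
Theorem~\ref{thm:exchange} to the relaxed system without its slacks, with $d'=0$. It
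has at most $m+1$ terms, so by induction on $\|d\|$,
\[
  \sqrt{Y(d)Z}\le(m+1)\sqrt{C^{\|d\|-1}Z\cdot\varrho Z},
\]
which proves the claim.

Give all sites the same activity $\lambda$. Start at $\lambda=1$, and multiply by
$1-1/(4mR)$ until $\lambda\le1/(4mC)$. Take $\kappa$ to be the square of the final
value. No edge is ever heavy, so Lemma~\ref{lem:anneal} needs no oracle. At the end,
\[
  Z_s(0)\le Z\sum_{p\ge0}(\lambda C)^{\|p\|}=Z(1-\lambda C)^{-2m}\le2Z.
\]
Hence $\mu_s(p=0)=Z/Z_s(0)$ is at least $1/2$. We estimate this probability by
sampling and multiply by the estimate of $Z_s(0)$.
\end{proof}

\begin{corollary}\label{cor:apps}
With $b$ in unary, there is an FPRAS for each of the following.
\begin{enumerate}
\item[(a)] The $b$-matchings of an arbitrary graph with capacities $c$, that is, the
integer vectors $0\le x\le c$ with $\sum_{e\ni v}x_e\le b_v$ for all $v$.
\item[(b)] The loopless multigraphs on $n$ labeled vertices with degree sequence $b$,
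that is, the symmetric nonnegative integer matrices with zero diagonal and row
sums $b$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), we may assume $c_e\le\max_vb_v$. Add at each vertex a pendant edge of
capacity $b_v$ to obtain equalities. From a near-solution we get a $b$-matching by
removing at most two units from the graph edges. The near-solution is determined by
this $b$-matching, the removed units, and the defect. So $\varrho$ is polynomial.

For (b), use the complete graph with all capacities $\|b\|$, and assume $Z\ge1$.
By parity, a nonzero defect of a near-solution has norm $2$. While some vertex has
excess degree, delete an edge at it. After at most two deletions, either we have a
solution, or the defect is $-\one_u-\one_v$. If $u\ne v$, add the edge $uv$. If
$u=v$, some edge $u'u''$ avoids $u$, since otherwise $b_u$ would exceed the sum of
the other degrees. Replace it by $uu'$ and $uu''$. So every near-solution is within
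five unit changes of a solution, and we may take $\varrho=n^{10}$.
\end{proof}

\section{A Recursive Algorithm}\label{sec:recursive}

We now remove the hypothesis on near-solutions.

\begin{theorem}\label{thm:main}
The number of solutions of any matching system can be approximated within a factor
$1+\eps$, with probability at least $3/4$, in time $N^{O(\log N)}\poly(1/\eps)$.
\end{theorem}

We may assume there are no pendant edges. Indeed, adding all the constraints shows
that in every solution the pendant variables sum to $\sum_vb_v$ modulo $2$. Let
$b_0\in\{0,1\}$ be this residue, and add the constraint
$\sum_{e\text{ pendant}}x_e-2x_0=b_0$ with a new loop $x_0\in[0,\sum_ec_e]$. This
preserves $Z$ and increases $N$ by at most a constant factor.

\begin{definition}
Let $1/(5m)\le\delta\le R/2$. The activities $s$ are \textbf{$\delta$-balanced} if
$|\E_{\mu_s}p_u-\delta|\le\delta/50$ for every site $u$.
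\end{definition}

Balanced activities satisfy $r_e\le3$. To see this, fix the halves. Then
$\min\{p_{e,+},p_{e,-}\}$ takes each value $j\in[0,R-|y_e-y'_e|]$ with probability
proportional to $r_e^j$. If $r_e>3$, its mean is at least $R-c_e-1>0.9R$, which is
too large.

Throughout this section, heavy edges are defined by the threshold
\[
  \kappa=10^{-8}m^{-8}R^{-3}.
\]

\begin{lemma}\label{lem:small}
If $s$ is $\delta$-balanced, every cluster has at most $0.52m$ edges.
\end{lemma}
\begin{proof}
Fix a cluster $B$, with $m_B$ edges. Until the last paragraph, all sites belong to
edges of $B$. For a list $U$ of sites, define
\[
  g(U)=\Bigl(\prod_{u\in U}s_u\Bigr)\,Z_s\Bigl(\sum_{u\in U}u\Bigr)\Big/Z_s(0).
\]
By Lemma~\ref{lem:absorb}, $g(u)\le2$ and $g(u,v)\le4$. Decreasing slacks by one
shows that under $\mu_s$,
\begin{equation}\label{eq:slackprob}
  \Pr(p_u\ge1)\le g(u),\qquad \Pr(p\ge\one_u+\one_v)\le g(u,v).
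\end{equation}
In particular $g(u)\ge\E p_u/R\ge\gamma$, where $\gamma=1/(6mR)$. We will show that
$g(u,v)$ is small for all sites $u,v$ of $B$, including $u=v$.

Call sites $v,v'$ \emph{linked} if $g(U,v,v')\le10\kappa$ whenever $U$ is empty or a
single site. The sites $v$ and $-v$ of an edge $e$ are linked, because
$g(U,v,-v)=r_e\,g(U)\le2\kappa$.

We claim that distinct edges $e,e'$ of $B$ with a common vertex have a linked pair of
sites. Choose a half of each at that vertex. To \emph{undo} a site $v$ of $e$ is to
change the chosen half by one, so that $y_e-y'_e$ moves in the direction opposite to
$v$. There are sites $v$ of $e$ and $v'$ of $e'$ such that undoing both preserves the
constraint at the common vertex. The same is true of $-v$ and $-v'$. Since
$r_er_{e'}<\kappa^2$, we may choose the pair with $s_vs_{v'}<\kappa$.

If $U$ is $-v$ or $-v'$, then $g(U,v,v')\le2\kappa$ as before. Otherwise, divide the
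configurations counted by $g(U,v,v')$ into three classes.
\begin{itemize}
\item If $p_{-v}\ge1$, decrease it by one, which removes the defect $v$. These
configurations contribute at most $r_e\,g(U,v')\le4\kappa$.
\item Those with $p_{-v'}\ge1$ likewise contribute at most $4\kappa$.
\item If $p_{-v}=p_{-v'}=0$, then $y_e-y'_e$ is nonzero and has the sign of $v$, and
similarly for $e'$. Undo both sites. Each chosen half moves toward the other half of
its edge, so it stays in range. This removes both defects and is injective. These
configurations contribute at most $s_vs_{v'}\,g(U)\le2\kappa$.
\end{itemize}
So $v$ and $v'$ are linked, and the links connect all the sites of $B$.

Next, for any sites $u,v,v'$,
\begin{equation}\label{eq:triangle}
  \sqrt{g(u,v')g(v)}\le\sqrt{g(u,v)g(v')}+\sqrt{g(v,v')g(u)}+\sqrt{g(u,v,v')}.
\end{equation}
If $v\in\{u,v'\}$ or $u=-v'$, one term on the right equals the left side. Otherwise
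this is Theorem~\ref{thm:exchange} for the relaxed system, with $d=u+v'$, $d'=v$, and
$\sigma=-v$. When $v$ and $v'$ are linked, dividing \eqref{eq:triangle} by
$\sqrt{g(v)g(v')}$ gives
\[
  \sqrt{\frac{g(u,v')}{g(v')}}\le\sqrt{\frac{g(u,v)}{g(v)}}+\frac{8\sqrt\kappa}{\gamma}.
\]
Start from $v=-u$, where $g(u,v)<\kappa$, and follow fewer than $2m$ links. We obtain
$g(u,v)\le512m^2\kappa/\gamma^2$ for all sites $u,v$ of $B$.

Let $p_B\le2mR$ be the total slack on $B$. By \eqref{eq:slackprob} and a union bound,
\[
  \E p_B\le\Pr(p_B=1)+2mR\cdot4m^2\cdot\frac{512m^2\kappa}{\gamma^2}
  \le\Pr(p_B=1)+\frac{\delta}{100}.
\]
The original system is feasible and has no pendant edges, so $\sum_vb_v$ is even.
Adding the constraints of the relaxed system then shows that the total slack is
even. Hence $p_B=1$ forces some slack outside $B$ to be positive, and
\[
  2m_B\cdot0.98\,\delta\le\E p_B\le2(m-m_B)\cdot1.02\,\delta+\delta/100 .
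\]
This gives $m_B\le0.52m$.
\end{proof}

It remains to reach a small value of $\delta$ while staying balanced. Write
$s_u=\exp(\xi_u)$, and define
\[
  F_\delta(\xi)=\log Z_s(0)-\delta\sum_u\xi_u .
\]
The gradient of $F_\delta$ has coordinates $\E_{\mu_s}p_u-\delta$. Its Hessian is the
covariance matrix of $p$, whose eigenvalues lie in $[0,\Lambda]$ for $\Lambda=2mR^2$.
Algorithm~\ref{alg:count} keeps the gradient small as $\delta$ decreases. Its tolerance
$\eta=1/\poly(N)$ is fixed in the proof of Lemma~\ref{lem:path}.

\begin{algorithm}[h]
\caption{Approximating $Z$ within a factor of $2$, for a system without pendant edges}
\label{alg:count}
\begin{algorithmic}[1]
\Procedure{Balanced-Count}{$A,b,c$}
\State If the system is infeasible, return $0$. If it has no edges, return $1$.
\State $\xi\gets0$, \ $\delta\gets R/2$
\While{$\delta>1/(4m)$}
  \State By sampling from $\mu_s$, find $h$ with
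         $\|h-\nabla F_\delta(\xi)\|_2\le\eta$.
  \If{$\|h\|_2\le\delta/200$}
     \State $\delta\gets\delta\,(1-1/(800m))$
  \Else
     \State $\xi\gets\xi-h/\Lambda$
  \EndIf
\EndWhile
\State \textbf{return} an estimate of $Z_s(0)\cdot\mu_s(p=0)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

The samples and estimates come from Lemma~\ref{lem:anneal}, applied to the sequence
of activities visited so far. Cluster systems are counted by recursive calls, with
the accuracy improved by Theorem~\ref{thm:boost}.

\begin{lemma}\label{lem:path}
Suppose all the estimates on line 5 are correct. Then the loop ends after $\poly(N)$
iterations, and $s$ is always $\delta$-balanced. Each update of $\xi$ changes every
weight by a factor in $[1/2,2]$.
\end{lemma}
\begin{proof}
Assume $\eta\le10^{-4}/m$. We first bound the number of iterations during which $s$
remains balanced. Since $Z\ge1$, the configurations with $y=y'$ give
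\[
  F_\delta(\xi)\ge\sum_e\Bigl(\log\sum_{j=0}^Rr_e^j-\delta\log r_e\Bigr)\ge0 .
\]
Initially $F_\delta(\xi)\le\poly(N)$. Lowering $\delta$ to $\delta'$ changes it by
$(\delta-\delta')\sum_e\log r_e\le(\delta-\delta')m\log3$, so these updates raise it
by at most $mR$ in total. There are $O(m\log N)$ of them. An update of $\xi$ has
$\|h\|_2\ge1/(800m)\ge4\eta$, so it lowers $F_\delta$ by at least
\[
  \frac{\langle\nabla F_\delta,h\rangle}{\Lambda}-\frac{\|h\|_2^2}{2\Lambda}
  \ge\frac{\|h\|_2^2}{4\Lambda}\ge\frac1{4\Lambda(800m)^2}.
\]
Hence the number of these iterations is at most some $t^*=\poly(N)$ that does not
depend on $\eta$. Set $\eta=10^{-4}/(mt^*)$.

We now show that $\|\nabla F_\delta\|_2\le\delta/50$ throughout, which implies balance.
At the start, given the halves, each slack of $e$ is uniform on an interval whose
center is within $c_e/2$ of $R/2$. So the norm is at most $N\le\delta/100$. Just after
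$\delta$ is lowered to $\delta'$, the norm is at most
\[
  \frac{\delta}{200}+\eta+\sqrt{2m}\cdot\frac{\delta}{800m}\le\frac{\delta'}{100}.
\]
For an update of $\xi$, let $H$ be the average Hessian along the step. The new
gradient is
\[
  (I-H/\Lambda)\nabla F_\delta-(H/\Lambda)(h-\nabla F_\delta),
\]
so its norm exceeds the old norm by at most $\eta$. Since $\delta\ge1/(5m)$ always,
the norm never exceeds $\delta/100+t^*\eta\le\delta/50$.

Finally, an update changes the logarithm of a weight by
$|\langle h,p\rangle|/\Lambda\le(R/50)\sqrt{2m}\,R/\Lambda<\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:path}, the activities visited by Algorithm~\ref{alg:count} satisfy
the hypotheses of Lemma~\ref{lem:anneal}. Each gradient is estimated from polynomially
many samples, since the slacks are bounded by $R$. When the loop ends, the expected
total slack is at most $2m\cdot1.02/(4m)=0.51$. So $\mu_s(p=0)\ge0.49$, and we can
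estimate $Z=Z_s(0)\,\mu_s(p=0)$ within a factor of $2$.

The algorithm makes $\poly(N)$ requests for counts of cluster systems, each to
accuracy $1/\poly(N)$. By Theorem~\ref{thm:boost}, these reduce to $\poly(N)$ recursive
calls for factor-$2$ approximations. We repeat estimates and take medians so that all
of them are correct with probability at least $3/4$. We abort if a cluster is ever
larger than Lemma~\ref{lem:small} allows, or if the loop exceeds $t^*$ iterations. This
happens only after an estimate has failed.

Let $\mathsf T(m)$ bound the running time on systems with at most $m$ edges, none of
them pendant, and size at most $N$. By Lemma~\ref{lem:small},
\[
  \mathsf T(m)\le N^{O(1)}\bigl(1+\mathsf T(\lfloor0.52m\rfloor)\bigr).
\]
Hence $\mathsf T(m)\le N^{O(\log N)}$. One more application of
Theorem~\ref{thm:boost} gives accuracy $1+\eps$.
\end{proof}

We remark that the only superpolynomial cost is the polynomial overhead paid at each
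level of the recursion. For perfect matchings, the cycle exchanges of~\cite{OAImatch}
avoid recursion altogether. We do not know a substitute for them when edges have
multiplicities, and whether every matching system has an FPRAS remains open.

\end{document}
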